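\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{mrem}{Remark}
\newtheorem{mthm}{Theorem}
\newtheorem{mpro}{Proposition}
\newtheorem{mcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\begin{document}

\title{The fractional Lane--Emden equation on a half space beyond the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dirichlet problem for $(-\Delta)^{\alpha/2}u=u^p$ on a half space of $\R^n$ has no positive solution when $1<p\le\frac{n+\alpha}{n-\alpha}$. We show that this exponent is {\em sharp} if $n>2+\alpha$, by constructing a positive solution for every slightly larger $p$. We show that it is {\em not sharp} if $n<2+\alpha$: non-existence then holds whenever $p(n-1-\alpha)<n-1$, with no further assumption on the solution. In every dimension and for every $p>1$, we also rule out solutions that are monotone or bounded on slabs.

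The proofs include the Laplacian. For this operator, the half space Liouville theorem holds for all $p>1$ in dimension three, and fails for some $p$ in each dimension $n\ge5$.
\end{abstract}

\section{Introduction}

For $0<\alpha<2$, the fractional Laplacian is given by
$$(-\Delta)^{\alpha/2}u(x)=C_{n,\alpha}\,PV\int_{\R^n}\frac{u(x)-u(y)}{|x-y|^{n+\alpha}}\,dy .$$
This makes sense if $u$ is $C^{1,1}$ near $x$ and belongs to
$$L_\alpha=\Big\{u \;\Big|\; \int_{\R^n}\frac{|u(x)|}{1+|x|^{n+\alpha}}\,dx<\infty\Big\}.$$
Let $n\ge2$, $p>1$ and $\R^n_+=\{x_n>0\}$. We study
\be
\left\{\begin{array}{ll}
(-\Delta)^{\alpha/2}u=u^p, & x\in\R^n_+,\\
u=0, & x\notin\R^n_+ .
\end{array}\right.
\label{P}
\ee
A {\em positive solution} is a function $u\in L_\alpha\cap C^{1,1}_{loc}(\R^n_+)\cap C(\R^n)$ that satisfies (\ref{P}) and is positive in $\R^n_+$. When $n\ge3$ we also allow $\alpha=2$, and then mean a classical solution with no condition at infinity. Put $p_*=\frac{n+\alpha}{n-\alpha}$.

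Chen, Li and Li \cite[Theorem 5]{CLL} proved the following result by their direct method of moving planes. An approach through integral equations is in \cite{CFY}, and the case $\alpha=2$ is due to Gidas and Spruck \cite{GS}.

\begin{mpro} (Chen--Li--Li)
If $1<p\le p_*$, then (\ref{P}) has no positive solution.
\label{p1}
\end{mpro}

The known results for larger $p$ impose conditions on $u$. For $\alpha<2$, Fall and Weth \cite{FW} and Quaas and Xia \cite{QX} excluded {\em bounded} solutions when $p(n-1-\alpha)<n-1+\alpha$. The monotonicity behind that result was recently extended in \cite[Theorem 1.1]{CGW}.

\begin{mpro} (Chen--Guo--Wu)
Let $0<\alpha<2$. If a positive solution of (\ref{P}) is bounded on every slab $\{0<x_n<L\}$, then it is increasing in $x_n$.
\label{p2}
\end{mpro}

More is known for $\alpha=2$. For every $p>1$, there are no positive solutions that are bounded \cite{CLZ}, monotone or bounded on slabs \cite{DSS} (see also \cite{LS}), or stable outside a compact set \cite{DFP}. The unrestricted problem for $p>p_*$ is posed as open in \cite{DSS}. According to \cite{LS}, it is unknown for $n\ge3$ whether every solution is monotone.

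{\em Does Proposition \ref{p1} hold for all $p>1$? If not, is $p_*$ the true threshold?}

We shall see that the answer depends on the sign of $n-2-\alpha$.
\bigskip

\leftline{\bf Key Ingredients}
\smallskip

We regard $u^p$ as a mass that attracts itself and is repelled by the boundary. The balance of these forces is expressed by a {\em virial identity}, that is, a Pohozaev identity in integral form (Lemma \ref{virial}). Localized identities of this kind were used for subcritical systems on the whole space in \cite{O} and \cite{MW}. In Section 2 we test the identity with a vector field built from the solution, and obtain an {\em interior energy estimate} for supercritical exponents (Theorem \ref{energy}). In Section 4 we use it in the opposite direction, to bring infinitely many bubbles into equilibrium.
\bigskip

\leftline{\bf Applications to the Half Space Problem}
\smallskip

In Section 3 we prove two non-existence theorems.

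\begin{mthm}
Assume that $n<2+\alpha$, $p>1$ and $p(n-1-\alpha)<n-1$. Then (\ref{P}) has no positive solution.
\label{t1}
\end{mthm}

This range is strictly larger than that of Proposition \ref{p1}. It contains every $p>1$ if $n\le1+\alpha$.

\begin{mthm}
For any $n$ and any $p>1$, problem (\ref{P}) has no positive solution that is nondecreasing in $x_n$. Hence it has none that is bounded on every slab.
\label{t2}
\end{mthm}

Theorem \ref{t2} is new for $\alpha<2$; for $\alpha=2$ it is the result of \cite{DSS}. Our main theorem, proved in Section 4, shows that the extra hypothesis cannot be removed.

\begin{mthm}
Assume that $0<\alpha\le2$ and $n>2+\alpha$. There is $p^*>p_*$ such that (\ref{P}) has a positive solution for every $p\in(p_*,p^*)$. This solution is smooth in $\R^n_+$ and unbounded on $\{0<x_n<3\}$.
\label{t3}
\end{mthm}

\begin{mcor}
The problem $-\Delta u=u^p$ in $\R^n_+$, $u=0$ on $\partial\R^n_+$, has no positive classical solution if $n=3$ and $p>1$. It has one if $n\ge5$ and $p$ is slightly larger than $\frac{n+2}{n-2}$.
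\end{mcor}

\begin{mrem}
(i) The solutions in Theorem \ref{t3} are not monotone. So Proposition \ref{p2} is false without the bound on slabs, and so is its analogue for the Laplacian.

(ii) Adding variables gives solutions for $p$ slightly above $\frac{m+\alpha}{m-\alpha}$, for every integer $m$ with $2+\alpha<m\le n$.

(iii) We do not determine all exponents for which solutions exist. We also leave open whether $p_*$ is sharp in the two borderline cases $(n,\alpha)=(3,1)$ and $(4,2)$.
\end{mrem}

\begin{mrem}
The construction draws on several known ideas. A slightly supercritical power was balanced against the interaction of bubbles in \cite{DFM}. Infinite lattices of bubbles were treated in weighted sup norms in \cite{LWX}, where a lattice on a line also requires $n\ge5$. Chains and networks of bumps for the Schr\"odinger equation appear in \cite{M} and \cite{AMPW}. Local Pohozaev identities were used to remove Lagrange multipliers in \cite{PWY}.
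\end{mrem}

\section{Various Identities and Estimates}

Throughout the paper,
$$N=n-\alpha,\qquad \beta=\frac{\alpha}{p-1},\qquad \kappa=N-2\beta,\qquad \epsilon=\frac N2-\frac n{p+1},$$
and $F(u)=u_+^{p+1}/(p+1)$. Both $\epsilon$ and $\kappa=\frac{2(p+1)}{p-1}\epsilon$ have the sign of $p-p_*$. We write $a\approx b$ if $cb\le a\le Cb$ with positive constants $c,C$. A kernel and its integral operator are denoted by the same letter.

\subsection{The Green's Function}

Let $I(x)=\bar c\,|x|^{-N}$ be the fundamental solution. The Green's function of $\R^n_+$ is (see \cite{FW})
$$G(x,y)=\bar a\,I(x-y)\int_0^{4x_ny_n/|x-y|^2}s^{\alpha/2-1}(1+s)^{-n/2}\,ds,$$
where $1/\bar a$ is the integral over $(0,\infty)$. We set $G=0$ if $x$ or $y$ is outside $\R^n_+$. By \cite[Theorem 4.1]{CFY}, a locally bounded $u\in L_\alpha$ that is positive in $\R^n_+$ solves (\ref{P}) if and only if
\be u=Gu^p. \label{IE}\ee
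For $\alpha=2$, the Riesz decomposition gives $u=Gu^p+cx_n$ with $c\ge0$, and $c=0$ because $G(x_n^p)=\infty$. By the usual bootstrap, positive solutions are smooth in $\R^n_+$.

Put $H=I-G$ and, for $x,y\in\R^n_+$,
$$\Gamma(x,y)=\bar a\bar c\,(4x_ny_n)^{\alpha/2}\big(|x-y|^2+4x_ny_n\big)^{-n/2}.$$
Since $|x-y|^2+4x_ny_n\approx(x_n+|x-y|)^2$, a direct computation gives
\be
\nabla_xG=-(NG+2\Gamma)\frac{x-y}{|x-y|^2}+\frac{\Gamma}{x_n}e_n,\qquad
G\approx\Big(1+\frac{x_n}{|x-y|}\Big)^N\Gamma .
\label{G}
\ee
Moreover, $H\ge0$ and
\be
H+x_n|\nabla_xH|\le C(x_n+|x-y|)^{-N},\qquad x\in\R^n_+,\ y\in\R^n .
\label{H}
\ee
This is clear for $y_n\le0$. For $y_n>0$ it follows from
$$H=\bar a\bar c\,(4x_ny_n)^{\alpha/2}\int_1^\infty s^{\alpha/2-1}\big(|x-y|^2+4sx_ny_n\big)^{-n/2}ds .$$

\begin{lem}
Let $u$ be a positive solution and $f=u^p$. Let $B=B_r(z)$ with $8r\le z_n$, and put $\lambda_B=\inf_Bu$ and $g=f1_{4B}$. Then

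(i) $Ig\le Cu$ in $4B$, $\;\int g\le Cr^N\lambda_B$, and $\lambda_B\le Cr^{-\beta}$;

(ii) $|u-Ig|+r|\nabla(u-Ig)|\le C\lambda_B$ in $3B$;

(iii) if $8r=z_n$, then $\lambda_B\le C\,\Gamma f$ in $4B$.
\label{harnack}
\end{lem}

{\bf Proof.} On $4B\times4B$ we have $G\ge cI\ge cr^{-N}$. Together with $\int g\ge|B|\lambda_B^p$, this gives (i).

For (ii), write $u-Ig=G(f-g)-Hg$. If $x,x'\in3B$ and $y\notin4B$, then $G(x,y)+r|\nabla_xG(x,y)|\le CG(x',y)$ by (\ref{G}). The term $Hg$ is controlled by (\ref{H}) and (i).

If $8r=z_n$, then by (\ref{G}) the mean of $G(\cdot,y)$ over $B$ is at most $C\Gamma(x,y)$ for every $x\in4B$. This gives (iii).

\subsection{A Virial Identity}

\begin{lem}
Let $K(x,y)$ be $I(x-y)$ or $G(x,y)$, and let $X$ be a Lipschitz vector field with compact support in $\R^n_+$. Assume that $f$ is $C^1$ near this support and that $K|f|$ is locally bounded. Then
$$\int fX\cdot\nabla Kf=\frac12\iint\big[X(x)\cdot\nabla_xK+X(y)\cdot\nabla_yK\big]f(x)f(y)\,dx\,dy .$$
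\label{virial}
\end{lem}

{\bf Proof.} Since $\nabla I$ is odd and (\ref{H}) holds, $\int_{|x-y|>r}\nabla_xK\,f(y)dy$ tends to $\nabla Kf$ uniformly on the support of $X$ as $r\to0$. Symmetrize the truncated double integral in $x$ and $y$. The resulting bracket is $O(|x-y|^{-N})$ near the diagonal, so we may let $r\to0$.

\subsection{An Interior Energy Estimate}

\begin{thm}
Assume that $p>p_*$ and $p(N-1)<n-1$. Let $u$ and $B$ be as in Lemma \ref{harnack}. Then for every $\tau>0$,
$$\int_Bu^{p+1}\le\tau\int_{4B}u^{p+1}+C_\tau\,\lambda_B\int_{4B}u^p,$$
where $C_\tau$ depends only on $\tau,n,\alpha,p$.
\label{energy}
\end{thm}

{\bf Proof.} By scaling, let $B$ have radius $1$. Write $\lambda=\lambda_B$, $m=\int g$ and $E=\int_{4B}u^{p+1}$. By Lemma \ref{harnack}, $m\le C\lambda\le C$ and $\int g\,Ig\le CE$.

{\em Step 1.} Let $M$ be large. Call an open ball of radius $r$ {\em heavy} if the integral of $g$ over it exceeds $Mmr$. Let $A_l\subset\R$ be the union of the projections of all heavy balls to the $x_l$-axis. The one-dimensional Vitali lemma gives $|A_l|\le C/M$. Define a vector field $Y$ by
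$$Y_l(x)=|A_l\cap(-\infty,x_l)|,\qquad l=1,\dots,n .$$
Then $|Y|\le C/M$, $\,{\rm div}\,Y\le n$ and $(Y(x)-Y(y))\cdot(x-y)\ge0$. If $x$ and $y$ lie in a common heavy ball, then $Y(x)-Y(y)=x-y$.

For $x\in2B$, let $v(x)$ be the integral of $I(x-y)g(y)$ over those $y$ that share no heavy ball with $x$. Put $v=0$ outside $2B$. Take a cutoff $0\le\phi\le1$ supported in $2B$ and equal to $1$ on $B$. Apply Lemma \ref{virial} to $I$, $g$ and $X=\phi Y$. With Lemma \ref{harnack}(ii), we get
\begin{eqnarray*}
&&\frac N2\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}I(x-y)g(x)g(y)\\
&&\qquad=\int F(u)\,{\rm div}X+O(m\lambda)\;\le\;\frac n{p+1}\int\phi u^{p+1}+\frac{CE}M+Cm\lambda .
\end{eqnarray*}
The left side is at least $\frac N2\int\phi g(Ig-v)-CE/M$, and $\int\phi g\,Ig=\int\phi u^{p+1}+O(m\lambda)$. By Young's inequality,
\be
\epsilon\int_Bu^{p+1}\le\frac{CE}M+C_M\int v^{p+1}+Cm\lambda .
\label{e1}
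\ee

{\em Step 2.} We have $v\le C\sum r^{-N}v_r$, summed over dyadic $r\le8$. Here $v_r(x)=0$ if $B_r(x)$ is contained in a heavy ball, and $v_r(x)=\int_{B_r(x)}g$ otherwise. Thus $v_r\le Mmr$. For $r\le\rho$ and any $z$, we also have $\int_{B_\rho(z)}v_r\le CMm\rho r^n$; indeed, the integral vanishes if $B_{2\rho}(z)$ is heavy.

The hypothesis $p(N-1)<n-1$ is equivalent to $N-1<\beta$. Fix $\nu$ with $\max\{N-1,0\}<\nu<\beta$. For $\rho\le2$,
$$\Big(\rho^{-n}\!\int_{B_\rho(z)}\!v^p\Big)^{1/p}\le C_M\Big[\sum_{r\le\rho}r^{1-N}\Big(\frac r\rho\Big)^{\frac{n-1}p}+\sum_{\rho<r\le8}r^{1-N}\Big]\le C_M\rho^{-\nu}.$$
Let $I_\rho=I1_{\{|x|<\rho\}}$. H\"older's inequality on dyadic shells gives
$$\sup I_\rho(v^{p-1})\le C_M\rho^{a},\qquad a=\alpha-\nu(p-1)>0 .$$
Now $v\le I_\rho g+C\rho^{-N}m$, and
$$I_\rho(x-y)I_\rho(x-z)\le CI(y-z)\big[I_\rho(x-y)+I_\rho(x-z)\big].$$
Therefore
$$\int v^{p+1}\le2\int v^{p-1}(I_\rho g)^2+C_M\rho^{-2N}m^2\le C_M\rho^aE+C_M\rho^{-2N}m\lambda .$$
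Insert this in (\ref{e1}), and choose first $M$ large and then $\rho$ small. Since $\epsilon>0$, the theorem follows.

\section{Non-existence of Positive Solutions}

In this section $u$ is a positive solution and $f=u^p$. We derive contradictions.

\subsection{Low Dimensions}

{\bf Proof of Theorem \ref{t1}.} By Proposition \ref{p1}, we may assume that $p>p_*$. Since $\beta>N-1$, we have $0<\kappa<1$. Let $D(x)=(R-|x|)_+$ and
$$J=\int_{\R^n_+}D^nu^{p+1},\qquad \Pi=\int_{\R^n_+}D^{n+1}\frac{f\,\Gamma f}{x_n}.$$

{\em Step 1.} We show that $\Pi\le CJ$. Let $\phi=D^{n+1}\min\{1,(x_n/h-1)_+\}$ with $h>0$. Apply Lemma \ref{virial} to $G$ and $X=\phi e_n$. By (\ref{G}),
\begin{eqnarray*}
\int\phi\frac{f\,\Gamma f}{x_n}&=&-\int F(u)\partial_n\phi\\
&&+\frac12\iint\frac{(\phi(x)-\phi(y))(x_n-y_n)}{|x-y|^2}(NG+2\Gamma)f(x)f(y).
\end{eqnarray*}
We have $|\phi(x)-\phi(y)|\le(k(x)+k(y))|x-y|$, where
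$$k=(n+1)D^n+h^{-1}D^{n+1}1_{\{x_n<2h\}} .$$
As $\Gamma\le CG$, the right side of the identity is at most $C\int ku^{p+1}$. Let $h\to0$. The second term of $k$ contributes nothing in the limit, since $u$ is continuous and vanishes on the boundary.

{\em Step 2.} Take a Whitney covering of $B_R(0)\cap\R^n_+$ by balls $B_i=B_{r_i}(x^i)$ such that the balls $4B_i$ have bounded overlap and $8r_i=\min\{x^i_n,D_i\}$, where $D_i=D(x^i)$. On $4B_i$ we have $D\approx D_i$ and $x_n\approx x_n^i$. Multiply the estimate of Theorem \ref{energy} by $D_i^n$, sum over $i$, and absorb the first term. This gives
$$J\le C\sum_iD_i^n\,\lambda_{B_i}\int_{4B_i}f .$$
Let $0<\tau<1$. By Lemma \ref{harnack}(iii), the balls with $x_n^i\le\tau D_i$ contribute at most $C\tau\Pi$. For the other balls $D_i\le8r_i/\tau$, so by Lemma \ref{harnack}(i) they contribute at most $C_\tau\sum r_i^{n+\kappa}\le C_\tau R^{n+\kappa}$.

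Taking $\tau$ small and using Step 1, we obtain $\Pi\le CR^{n+\kappa}$. Hence
$$\int_{B_{R/2}(0)\cap\R^n_+}\frac{f\,\Gamma f}{x_n}\le CR^{\kappa-1}\to0\quad\mbox{as }R\to\infty .$$
The integrand is positive, so this is impossible.

\subsection{Monotone Solutions}

The Schur test below, and the comparison of $u$ with a piecewise linear multiple of its limit as $x_n\to\infty$, were used for the Laplacian by Li and Souplet \cite{LS}.
\medskip

{\bf Proof of Theorem \ref{t2}.} Assume that $w=\partial_nu\ge0$. Put $V=u^{p-1}$ and $T\phi=G(V\phi)$.

{\em Step 1.} By (\ref{G}), $(\partial_{x_n}+\partial_{y_n})G\ge\Gamma/x_n$. Let $x^h=x+he_n$ with $h>0$. From (\ref{IE}),
\begin{eqnarray*}
u(x^h)-u(x)&\ge&\int_{\R^n_+}G(x,y)\big[f(y^h)-f(y)\big]dy\\
&&+\int_{\R^n_+}\big[G(x^h,y^h)-G(x,y)\big]f(y)dy ,
\end{eqnarray*}
and both integrands are nonnegative. Fatou's lemma gives
\be w\ge p\,Tw+\Gamma f/x_n>0 . \label{w}\ee
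By the Schur test, $T$ has norm at most $1/p$ on $L^2(Vdx)$.

{\em Step 2.} We bound the local energy. Let $D=(1-|x-x^0|)_+$ with $x^0_n\ge8$, and let $\phi=D^n$. Applying the bound on $T$ to $\phi u$, we get
$$\Big(1-\frac1p\Big)\int\phi^2u^{p+1}\le\iint_{D(x)\ge D(y)}(\phi(x)-\phi(y))^2G(x,y)f(x)f(y).$$
The pairs with $|x-y|\le\tau D(x)$ contribute at most $n^2\tau^2\int\phi^2u^{p+1}$. For the other pairs $\phi(x)^2G(x,y)\le C_\tau$, so by Lemma \ref{harnack}(i),(ii) they contribute at most $C_\tau$. Hence
\be \int_{B_{1/2}(x^0)}u^{p+1}\le C. \label{loc}\ee
By monotonicity, this holds for all $x^0\in\R^n$. So $v(x)=\lim_{h\to\infty}u(x^h)$ is finite almost everywhere. It does not depend on $x_n$, and Fatou's lemma gives $v\ge Iv^p$.

{\em Step 3.} Let $L>0$, $S=\{0<x_n<L\}$ and
$$\psi(x_n)=\tfrac12+\tfrac12\max\{-1,\min\{x_n/L,1\}\}.$$
For $x_n>0$ and all $h$, we have $\psi(x_n+h)+\psi(x_n-h)\le2\psi(x_n)$. Therefore $G(v^p\psi)\le I(v^p\psi)\le v\psi$ in $\R^n_+$.

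The function $z=(u-v\psi)_+$ vanishes outside $S$ and satisfies $u^p\le Vz+v^p\psi$. It follows that $z\le Tz$. Let $T_0$ be the part of $T$ in which $x\in S$ and $|x-y|<L$. By (\ref{G}) and (\ref{w}),
$$z\le T_0z+C1_S\,\Gamma f\le T_0z+CLw .$$
Iterating, and using $Tw\le w/p$, we get $z\le T_0^kz+C'Lw$ for all $k$. By Step 1 and (\ref{loc}),
$$\int_{B_R(0)}V(T_0^kz)^2\le p^{-2k}\int_{B_{R+kL}(0)}u^{p+1}\to0\quad\mbox{as }k\to\infty .$$
Thus $z\le C'Lw$ almost everywhere, and then $z\le T^kz\le C'Lp^{-k}w\to0$.

We have shown that $u\le v\psi$. Letting $L\to\infty$ gives $u\le v/2$, which contradicts the definition of $v$. The second assertion of the theorem follows from Proposition \ref{p2} if $\alpha<2$, and is in \cite{DSS} if $\alpha=2$.

\section{Existence of Positive Solutions}

We now prove Theorem \ref{t3}, so $N>2$ and $\epsilon>0$ is small.
\smallskip

{\em The picture behind the proof is the following.} For $p$ slightly above $p_*$, a periodic row of bubbles is in equilibrium and behaves like a string under tension. As the period shrinks, the tension grows, while the mass per unit length tends to zero because $N>2$. The boundary pushes such a chain upward. We hold it down by a much finer chain that passes just beneath it at a right angle. That chain is held down by a third, and so on. The crossings move off to infinity, so the solution is locally bounded.

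\subsection{The Configuration}

Let $U$ be the multiple of $(1+|y|^2)^{-N/2}$ that solves $U=IU^{p_*}$. Put
$$Q=\int U^{p_*},\qquad \Sigma=\sum_{h\ge1}h^{-N},\qquad \eta=\frac{\alpha(N-2)}{2N},\qquad \sigma=\frac{N-2}{8nN}.$$
We shall choose, in this order, $A$ large, $\delta$ small, $\epsilon$ small and an integer $j_0$ large. From now on, the constants $c,C$ and those implicit in $O(\cdot)$ and $\approx$ depend only on $n$ and $\alpha$. We write $o(1)$ for a quantity that becomes as small as we wish, uniformly in all indices and unknowns, when $\epsilon$ is small and then $j_0$ is large.

Define $t=o(1)$ by
\be N\bar c\,\Sigma\,Q^2t^N=\epsilon\int U^{p_*+1}. \label{t}\ee
For $j\ge j_0$, let
$$d_j=e^{-j^2},\qquad \gamma_j=e^{-j^{3/2}},\qquad \theta_j=d_j^{\,\sigma},\qquad \mu_j=td_j,$$
$$q_j=Q\mu_j^{N-\beta},\qquad m_j=q_j/d_j,\qquad T_j=N\bar c\,q_j^2d_j^{-N-1},$$
and define $\ell_j$ by
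\be m_jm_{j+1}\ell_j^{1-N}=\theta_jT_j . \label{ell}\ee
The $j$-th chain will have period about $d_j$, slope of order $\theta_j$ and tension of order $T_j$. Its bubbles will have size about $\mu_j$ and mass about $q_j$. The next chain passes at distance $\ell_j$ below it.

Up to factors independent of $j$, we have $m_j=d_j^{(N-2+\kappa)/2}$ and $T_j=d_j^{\kappa-1}$. In each of the sequences above, consecutive terms have ratio $e^{O(j)}$. Positive powers of $\gamma_j$ are much smaller than $e^{-Cj}$, and positive powers of $d_j$ are much smaller than all powers of $\gamma_j$. So we may assume that $\kappa<1/4$, $\sum m_j\le1$, and
\be
\theta_{j-1}T_{j-1}=o(1)\theta_jT_j,\qquad d_j^{\,\sigma}\le d_j/\ell_j\le d_j^{\,\sigma/N},\qquad d_j^{-N/2}\le\ell_j^{1-N}.
\label{scales}
\ee

Let $e^j=e_1$ for odd $j$ and $e^j=e_2$ for even $j$. These are horizontal, as $n\ge3$. For $j\ge j_0$ and $i\in\mathbb Z$, the unknowns are numbers $a_{j,i},b_{j,i}$, vectors $v_{j,i},w_{j,i}\perp e^j$, and functions $\psi_{j,i}\in L^\infty(\R^n)$. With $\|\psi\|=\|(1+|y|)^{n+\eta}\psi\|_\infty$, we require
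\be
\begin{array}{c}
|a_{j,i}|,\ |b_{j,i}|,\ |w_{j,i}|\le\delta,\qquad \|\psi_{j,i}\|\le\delta^2,\qquad |v_{j,i}|\le A\theta_j,\\[1ex]
{\rm sgn}(i)\,v_{j,i}\cdot e_n\ge\theta_j/A\quad\mbox{ if }|i|d_j\ge\ell_j .
\end{array}
\label{set}
\ee
These conditions define a nonempty convex set $\mathcal P$. It is compact and metrizable in the product topology, where each $\psi_{j,i}$ carries the weak-$*$ topology.

Define nodes $z_{j,i}$, vertices $P_j=z_{j,0}$ and centers $\xi_{j,i}$ by $P_{j_0}=2e_n$ and
\begin{eqnarray}
z_{j,i+1}-z_{j,i}&=&d_j(1+b_{j,i})(e^j+v_{j,i}),\nonumber\\
z_{j+1,-\lfloor1/d_{j+1}\rfloor}&=&P_j-\ell_je_n,\label{anchor}\\
\xi_{j,i}&=&z_{j,i}+d_jw_{j,i}.\nonumber
\end{eqnarray}
Let $B_{j,i}=B_{d_j/4}(\xi_{j,i})$ and $r_j(x)=\min_i|x-\xi_{j,i}|$. We surround the $j$-th chain by the tube $\Omega_j=\{r_j\le2\rho_j\}$, where
$$\rho_j(x)=\min\Big\{\gamma_j(\ell_j+|x-P_j|),\ \gamma_j(\ell_j+|x-P_{j-1}|),\ d_j^{1/2}(1+|x-P_j|)\Big\}.$$
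Terms with index $j_0-1$ are always omitted. The function $\rho_j$ is $\gamma_j$-Lipschitz, and $\rho_j\ge\gamma_j\ell_j$, which is much larger than $d_{j-1}$. The next lemma is proved in the Appendix.

\begin{lem}
(i) For $k\ne j$ we have $|\xi_{j,i}-\xi_{k,l}|\ge c(\ell_j+\ell_k)$. For $j\ge j_0+2$ we have $|\xi_{j,i}-P_{j_0}|\ge c(j-j_0)$.

(ii) In $\Omega_j$ we have
$$r_{j+1}\ge c(\ell_j+|x-P_j|),\qquad r_{j-1}\ge c(\ell_{j-1}+|x-P_{j-1}|),$$
$$\min\{x_n-1,\ r_k-\ell_k\}\ge\gamma_j\theta_j(1+|x-P_j|)\quad\mbox{ for }|k-j|\ge2 .$$
\label{geom}
\end{lem}

Let $\mu_{j,i}=\mu_j(1+a_{j,i})^{1/(N-\beta)}$, and set
$$f_{j,i}(x)=\mu_{j,i}^{-\beta p}\,(U^{p_*}+\psi_{j,i})\Big(\frac{x-\xi_{j,i}}{\mu_{j,i}}\Big),\qquad f=\sum_{j,i}f_{j,i},\qquad u=Gf .$$
We look for a point of $\mathcal P$ at which $f=u_+^p$. Introduce the weights
$$\omega_{j,i}=\mu_j^{-\beta p}\Big(1+\frac{|x-\xi_{j,i}|}{\mu_j}\Big)^{-n-\eta},\qquad W_{j,i}=\mu_j^{-\beta}\Big(1+\frac{|x-\xi_{j,i}|}{\mu_j}\Big)^{-N}.$$
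Let $\omega_j,W_j$ be their sums over $i$, and $\omega,W$ their sums over $i$ and $j$. Since $I\omega_{j,i}\le CW_{j,i}$, we have $|f|\le C\omega$ and $|u|\le CW$.

If $\xi_{j,i_0}$ is a center nearest to $x$, then $|x-\xi_{j,i}|\approx r_j+|i-i_0|d_j$. Summing over $i$, we get
\be
\begin{array}{l}
\omega_j\approx\mu_j^{-\beta p}(1+r_j/\mu_j)^{-n-\eta}(1+r_j/d_j),\\[1ex]
W_j\approx\mu_j^{-\beta}(1+r_j/\mu_j)^{-N}(1+r_j/d_j).
\end{array}
\label{sums}
\ee
For $r_j\ge d_j$ this reads $\omega_j\approx m_j\mu_j^\eta r_j^{1-n-\eta}$ and $W_j\approx m_jr_j^{1-N}$. Since $(N-1)p_*=n-1+2\eta$, it also gives
\be W_j^p\le C(1+r_j/\mu_j)^{-\eta}\omega_j . \label{Wp}\ee
A slab of width $2d_j$ orthogonal to $e^j$ has $\omega_j$-mass at most $Cq_j$. Hence
\be \int_{B_\Lambda(x)}\omega\le C\Lambda\quad\mbox{ for all }x\mbox{ and all }\Lambda\ge1 . \label{growth}\ee

\begin{lem}
(i) In $\Omega_j$,
$$\omega-\omega_j\le m_j\mu_j^\eta\rho_j^{1-n-\eta}\le C\omega_j,\qquad W-W_j+H\omega\le m_j\rho_j^{1-N}\le CW_j,$$
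$$H\omega+\sum_{|k-j|\ge2}W_k\le d_j^{1/4}m_j\rho_j^{1-N}.$$

(ii) Outside the balls $B_{j,i}$, we have $W^p=o(1)\,\omega$.
\label{weights}
\end{lem}

{\bf Proof.} (i) Put $s=1+|x-P_j|$. By (\ref{H}) and (\ref{growth}), $H\omega\le Cx_n^{1-N}$. So by Lemma \ref{geom}(ii), the left side of the last inequality is at most $C(\gamma_j\theta_js)^{1-N}$. Likewise $\sum_{|k-j|\ge2}\omega_k\le C(\gamma_j\theta_js)^{1-n-\eta}$. On the other hand, $\rho_j\le d_j^{1/2}s$ and $\eta<\alpha$ give
$$m_j\rho_j^{1-N}\ge c_\epsilon d_j^{\frac{\kappa-1}2}s^{1-N},\qquad m_j\mu_j^\eta\rho_j^{1-n-\eta}\ge c_\epsilon d_j^{\frac{\kappa-1}2}s^{1-n-\eta},$$
with $c_\epsilon>0$ independent of $j$. As $\kappa<1/4$, $\eta<1$ and $n\sigma<1/8$, these remote terms gain a factor $d_j^{1/4}$. The chains $j\pm1$ satisfy $r_{j\pm1}\ge c\rho_j/\gamma_j$, so they gain a factor $e^{Cj}\gamma_j=o(1)$. The comparisons with $\omega_j$ and $W_j$ follow from (\ref{sums}).

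(ii) By (\ref{Wp}) and H\"older's inequality,
$$W^p\le C\Big(\sum_j(1+r_j/\mu_j)^{-\eta/(p-1)}\Big)^{p-1}\omega .$$
Here $r_j/\mu_j\ge1/(4t)$ for all $j$. By Lemma \ref{geom}(i), $r_j\ge c\ell_j$ for all $j$ with at most one exception. So the sum is $o(1)$ by (\ref{scales}). This proves the lemma.
\medskip

We record two consequences. For $\xi_{j,i}+\mu_{j,i}y\in B_{j,i}$,
\be
\mu_{j,i}^\beta\,u(\xi_{j,i}+\mu_{j,i}y)=U(y)+I\psi_{j,i}(y)+O(t^N)=O(U(y)),
\label{core}
\ee
where $|I\psi_{j,i}|\le C\delta^2U$. Also $\omega-\omega_{j,i}\le Ct^\eta q_jd_j^{-n}$ in $B_{j,i}$. Since $n-\beta p=N-\beta$, it follows that for each fixed $0<r\le1/4$,
\be
\int_{B_{rd_j}(\xi_{j,i})}f=q_j\big(1+a_{j,i}+O(\delta^2)+o(1)\big).
\label{mass}
\ee

The next three subsections define a map of $\mathcal P$ into itself. We mark its values by a hat.

\subsection{The Shape of the Bubbles}

Let $Z_0=y\cdot\nabla U+\frac N2U$ and $Z_l=\partial_lU$ for $1\le l\le n$. The bubble is nondegenerate: these functions span the solutions of $Z=I(p_*U^{p_*-1}Z)$ with $|Z|\le CU$. See \cite{DPS} for $\alpha<2$ and \cite{BE} for $\alpha=2$.

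The operator $\mathcal K\psi=p_*U^{p_*-1}I\psi$ is compact for the norm $\|\cdot\|$, because $\eta<\alpha$. So $1-\mathcal K$ has index zero and a kernel of dimension $n+1$. Its range is orthogonal to every $Z_l$, and hence is exactly $\{E\mid\int EZ_l=0,\ 0\le l\le n\}$.

Fix $h_0,\dots,h_n\in C_c^\infty(B_1(0))$ with $\int h_kZ_l$ equal to $1$ for $k=l$ and to $0$ otherwise. For each $E$ there is a unique $\psi=\mathcal JE$ such that
$$(1-\mathcal K)\psi=E-\sum_l\Big(\int EZ_l\Big)h_l,\qquad \int\psi Z_l=0\quad(0\le l\le n).$$
The operator $\mathcal J$ is bounded. By uniqueness, it is weak-$*$ continuous on bounded sets.

Define a partition of unity as follows: $\pi_{j,i}$ equals $1$ on $B_{j,i}$, equals $0$ on the other balls $B_{k,l}$, and equals $\omega_{j,i}/\omega$ elsewhere. Put
$$E_{j,i}(y)=\mu_{j,i}^{\beta p}\,(\pi_{j,i}u_+^p)(\xi_{j,i}+\mu_{j,i}y)-U^{p_*}-\mathcal K\psi_{j,i},\qquad \hat\psi_{j,i}=\mathcal JE_{j,i}.$$

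\begin{lem}
We have $\|\hat\psi_{j,i}\|\le\delta^2$. If $\hat\psi=\psi$, then there are bounded constants $c_{j,i}^l$ such that
\be
f-u_+^p=\sum_{j,i,l}c_{j,i}^l\,\mu_{j,i}^{-\beta p}\,h_l\Big(\frac{x-\xi_{j,i}}{\mu_{j,i}}\Big).
\label{mult}
\ee
\label{shape}
\end{lem}

{\bf Proof.} Fix $\Lambda$. For $|y|\le\Lambda$, Taylor's formula and (\ref{core}) give $|E_{j,i}|\le C\delta^4U^{p_*}+o(1)$. For $|y|\ge\Lambda$, Lemma \ref{weights}(ii) and (\ref{core}) give
$$|E_{j,i}|\le C(1+|y|)^{-n-\alpha}+o(1)(1+|y|)^{-n-\eta}.$$
Choosing $\Lambda^{\eta-\alpha}=\delta^4$, we obtain $\|E_{j,i}\|\le C\delta^4$. This proves the first claim. For the second, rescale the equations for the $\psi_{j,i}$ and add them.

\subsection{The Forces Acting on a Chain}

Fix $j$ and drop it from the notation, except in $r_j,\omega_j,W_j$ and $P_j$. Write $e=e^j$. For a Lipschitz field $X$ with compact support in $\R^n_+$, define
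\begin{eqnarray*}
\mathcal V(X)&=&\frac12\iint(X(x)-X(y))\cdot\nabla I(x-y)f(x)f(y)\\
&&-\int fX\cdot\nabla Hf+\int F(u)\,{\rm div}X .
\end{eqnarray*}
If $f$ is $C^1$ in $\R^n_+$, then Lemma \ref{virial} gives
\be \mathcal V(X)=\int(f-u_+^p)\,X\cdot\nabla u . \label{V}\ee

Let $\chi=\min\{1,(2-r_j/\rho)_+\}$. It is supported in $\Omega$, and $|\chi(x)-\chi(y)|\le C|x-y|/\rho(x)$ for $x\in\Omega$. We cut the chain by the functions
$$\Phi_i(x)=\min\big\{1,\big(2-3(x-z_i)\cdot e/d\big)_+\big\},\qquad \phi_i=\Phi_i-\Phi_{i-1}\ge0 .$$
Then $\chi\phi_i$ equals $1$ on $B_{j,i}$ and $0$ on all other balls $B_{k,l}$. On the part of $\Omega$ where $\phi_i\ne0$, we have $|x-z_i|\le C\rho(x)$, and hence $\rho(x)\approx\rho(z_i)$. By (\ref{sums}), (\ref{mass}) and Lemma \ref{weights},
\be \int\phi_i\,\omega_j\le Cq,\qquad \int\chi\phi_if\approx q . \label{cell}\ee

Let $R$ be an infinitesimal rigid motion. Then ${\rm div}R=0$, and $R(x)\cdot\nabla I(x-y)$ is antisymmetric in $x,y$. Write $\chi(x)=\min\{\chi(x),\chi(y)\}+(\chi(x)-\chi(y))_+$, and similarly for $\chi(y)$. We obtain
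\be
\mathcal V(\chi\phi_iR)=\mathcal C_i(R)-\mathcal C_{i-1}(R)+\int\phi_iR\cdot g,
\label{balance}
\ee
where
\begin{eqnarray*}
\mathcal C_i(R)&=&\frac12\iint\min\{\chi(x),\chi(y)\}(\Phi_i(x)-\Phi_i(y))\,R(x)\cdot\nabla I(x-y)f(x)f(y)\\
&&+\int\chi F(u)\,R\cdot\nabla\Phi_i,\\
g(x)&=&f(x)\int(\chi(x)-\chi(y))_+\nabla I(x-y)f(y)dy-\chi f\nabla Hf+F(u)\nabla\chi .
\end{eqnarray*}
Thus $\mathcal C_i$ records the force and torque transmitted across the $i$-th cut. Its absolute convergence is checked in the proof of Lemma \ref{internal}. The field $g$ is the external force density, and it is supported in $\Omega$.

\begin{lem}
Let $g_i=\int\phi_ig$. Then
$$\sum_i|g_i|\le C\theta T,\qquad \int\phi_i|x-z_i|\,|g|=o(1)\,d\,\theta T .$$
Moreover, there are numbers $s_i\approx\theta T\,d\,\ell^N(\ell+|i|d)^{-N-1}$ such that
$$\sum_i|g_i\cdot e_n+s_i|=o(1)\,\theta T .$$
\label{external}
\end{lem}

{\bf Proof.} Let $f^\pm$ be the sum over $l$ of the functions $f_{j\pm1,l}$, each restricted to the ball of radius $\gamma\ell$ about its center. These balls do not meet $\Omega$.

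{\em Step 1.} Put $\lambda=d^{\,\eta\sigma/(2N)}$. We claim that in $\Omega$,
\be
g=\chi f\,\nabla I(f^++f^-)+O\big(\lambda m\rho^{-N}\omega_j\big).
\label{gmain}
\ee
The term with $Hf$ is of this size by (\ref{H}) and Lemma \ref{weights}. So is $F(u)\nabla\chi$, by (\ref{Wp}), because $r_j\approx\rho$ on its support. The remaining error at $x$ is at most
$$C\omega_j(x)\,\rho(x)^{-1}\int_{\{\chi<1\}}I(x-y)\,|f-f^+-f^-|(y)\,dy .$$
The chains $k$ with $|k-j|\ge2$ are handled by Lemma \ref{weights}.

Let $\xi=\xi_{k,l}$ with $|k-j|\le1$, and put $\Lambda=\rho(x)+|x-\xi|$. The points $y$ at which $f_{k,l}$ enters the last integral satisfy
$$|y-\xi|\ge\gamma\ell,\qquad |y-\xi|+|x-y|\ge\Lambda/2 .$$
For $k=j$ this holds because $|y-\xi|\ge\rho(y)$. For $k=j\pm1$ it holds because $|x-\xi|\ge\rho(x)$. Treating the cases $|x-y|\ge\Lambda/4$ and $|x-y|<\Lambda/4$ separately, we see that $f_{k,l}$ contributes at most $Cq_k(\mu_k/(\gamma\ell))^\eta\Lambda^{-N}$ to the integral. By (\ref{scales}), the sum over $k$ and $l$ is at most
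$$e^{Cj}\big(d/(\gamma\ell)\big)^\eta m\rho^{1-N}\le\lambda m\rho^{1-N}.$$
This proves (\ref{gmain}).

{\em Step 2.} By the definition of $\rho$ and (\ref{scales}),
$$\sum_id\,\rho(z_i)^{-N}+\sup_i\rho(z_i)^{1-N}\le C\gamma^{-N}\ell^{1-N}.$$
Also $\lambda m^2\gamma^{-N}\ell^{1-N}=o(1)\theta T$ by (\ref{ell}). In view of (\ref{cell}), the error in (\ref{gmain}) is negligible in all three assertions.

By Lemma \ref{geom}(ii), in $\Omega$ we have
$$|\nabla If^+|\le\frac{Cm_{j+1}}{(\ell+|x-P_j|)^N},\qquad |\nabla If^-|\le\frac{Cm_{j-1}}{(\ell_{j-1}+|x-P_{j-1}|)^N}.$$
So $f^+$ contributes at most $C\theta T$ to $\sum|g_i|$, and $f^-$ contributes at most $C\theta_{j-1}T_{j-1}=o(1)\theta T$. Since $|x-z_i|\le C\rho(x)$, the two together contribute at most $C\gamma d\,\theta T$ to $\int\phi_i|x-z_i||g|$.

{\em Step 3.} It remains to compute the vertical force due to $f^+$. Let $\chi\phi_i(x)\ne0$ and $|y-\xi_{j+1,l}|<\gamma\ell$. Put
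$$\Lambda_{il}=\ell+|i|d+\big|l+\lfloor1/d_{j+1}\rfloor\big|\,d_{j+1}.$$
By (\ref{anchor}), $x_n-y_n=\ell+o(1)\Lambda_{il}$ and $|x-y|=(1+o(1))|z_i-\xi_{j+1,l}|\approx\Lambda_{il}$. Hence
$$\partial_nI(x-y)=-N\bar c\,\ell\,|z_i-\xi_{j+1,l}|^{-N-2}+o(1)\Lambda_{il}^{-N-1}.$$
The $l$-th piece of $f^+$ has integral and total variation comparable to $q_{j+1}$. Integrate in $x$ and $y$, using (\ref{cell}), and sum over $l$. The first term gives $-s_i$ with $s_i$ as stated. The second is negligible, since $\sum_{i,l}q\,q_{j+1}\Lambda_{il}^{-N-1}\le C\theta T$. This proves the lemma.
\medskip

The tension needed to balance $g$ is given by the vectors
$$\mathbf T_0=\Sigma\,Te,\qquad \mathbf T_i-\mathbf T_{i-1}=-g_i .$$
For $\nu\perp e$, consider the rotation about the $i$-th node
$$R_{i,\nu}(x)=((x-z_i)\cdot e)\,\nu-((x-z_i)\cdot\nu)\,e .$$
Define the new slopes $\hat v_i\perp e$ by requiring, for all $\nu\perp e$, that
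\be
(\mathbf T_i\cdot e)(\hat v_i\cdot\nu)=\mathbf T_i\cdot\nu+\frac1{d(1+b_i)}\int\phi_{i+1}R_{i+1,\nu}\cdot g .
\label{slope}
\ee
By Lemma \ref{external}, $|\mathbf T_i-\mathbf T_0|\le C\theta T$, and ${\rm sgn}(i)\mathbf T_i\cdot e_n\ge c\,\theta T$ for $|i|d\ge\ell$. The last term in (\ref{slope}) is $o(1)\theta T|\nu|$. The constants $c,C$ do not depend on $A$. We can therefore fix $A$ so that $\hat v$ satisfies (\ref{set}).

\subsection{The Balance Within a Chain}

Define $M_i\perp e$ by $M_i\cdot\nu=\mathcal C_i(R_{i,\nu})$. Let $\zeta_i=\min\{1,(2-8|x-\xi_i|/d)_+\}$ and
$$S_i=\mathcal V\big(\zeta_i(x-\xi_i)\big)+\frac N2\int\zeta_i(f-u_+^p)u .$$
For $k<l$, let $\bar b_{kl}=\bar b_{lk}$ be the mean of $b_k,\dots,b_{l-1}$. Define a linear operator $\mathcal L=(L^1,L^2,L^3)$ on bounded sequences $(a,b,w)$ by
\begin{eqnarray*}
L^1_i&=&\sum_{l\ne i}|l-i|^{-N}\big(a_i+a_l-N\bar b_{il}\big),\\
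L^2_i&=&\sum_{k\le i<l}(l-k)^{-N-1}\big(a_k+a_l-(N+1)\bar b_{kl}\big),\\
L^3_i&=&-\sum_{k\le i<l}(l-k)^{-N-2}\big((l-i)w_k+(i-k)w_l\big).
\end{eqnarray*}
The following lemma is proved in the Appendix.

\begin{lem}
$\mathcal L$ is invertible on $\ell^\infty$. Its inverse is convolution with a summable sequence of matrices.
\label{wiener}
\end{lem}

\begin{lem}
Uniformly in $i$ and $j$,
$$\mathcal E_i:=\Big(\frac{2S_i}{dT},\ \frac{\mathcal C_i(e)-\mathbf T_i\cdot e}{T},\ \frac{M_i}{dT}\Big)=\mathcal L(a,b,w)_i+O(\delta^2).$$
\label{internal}
\end{lem}

{\bf Proof.} With $X=\zeta_i(x-\xi_i)$, we have
\begin{eqnarray*}
S_i&=&\frac12\iint K_i(x,y)f(x)f(y)-\epsilon\int\zeta_iu_+^{p+1}\\
&&+\int F(u)(x-\xi_i)\cdot\nabla\zeta_i-\int f\Big(X\cdot\nabla+\frac N2\zeta_i\Big)Hf,
\end{eqnarray*}
where
$$K_i=(X(x)-X(y))\cdot\nabla I(x-y)+\tfrac N2(\zeta_i(x)+\zeta_i(y))I(x-y).$$
This kernel is $O(I(x-y))$. It vanishes when $\zeta_i(x)$ and $\zeta_i(y)$ are both $1$ or both $0$, and it equals $\frac N2I$ at $(\xi_i,\xi_l)$ for $l\ne i$. By (\ref{core}) and (\ref{t}),
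$$\epsilon\int\zeta_iu_+^{p+1}=\epsilon\mu^\kappa\Big(\int U^{p_*+1}+O(\delta^2)\Big)=dT\big(\Sigma+O(\delta^2)\big).$$

Move $z_i$ to the origin. Measure lengths in units of $d$, masses in units of $q$, and potentials in units of $qd^{-N}$. Then $T=N\bar c$ and $1/\rho=o(1)$. A ball of radius $\Lambda\ge1$ has $\omega_j$-mass at most $C\Lambda$. In $\Omega$ we have
$$|f|\le C\omega_j\le Ct^\eta r_j^{-n-\eta}(1+r_j),\qquad F(u)\le C\omega_jW_j\le Ct^\eta r_j^{-n-N-\eta}(1+r_j)^2 .$$
Since $N>2$, the terms of $S_i$ and $\mathcal C_i(R)$ containing $\nabla\zeta_i$ or $\nabla\Phi_i$ converge and are $O(t^\eta)$, whenever $|R|\le1+|x|$. The term containing $Hf$ is $o(1)$ by Lemma \ref{weights}. It remains to treat the double integrals.

{\em Step 1. Distant pairs.} Let $\Lambda$ be large. In $\mathcal C_i(R)$, consider the pairs with $\Lambda\le\max\{|x|,|y|\}\le2\Lambda$. Those with $|x-y|\ge\Lambda/4$ contribute at most $C\Lambda^{2-N}$ in absolute value. If $|x-y|<\Lambda/4$ and $\Phi_i(x)\ne\Phi_i(y)$, then $r_j\ge c\Lambda$ at both points. Since
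$$\int_{B_{2\Lambda}(0)}|\Phi_i(x+h)-\Phi_i(x)|\,dx\le C\Lambda^{n-1}|h|,$$
these pairs contribute at most
$$C\Lambda^{2(1-n-\eta)}\Lambda^n\int_{|h|<\Lambda}|h|^{-N}dh\le C\Lambda^{2-N}.$$
Summing dyadically, we see that $\mathcal C_i(R)$ converges absolutely and that the pairs outside $B_\Lambda(0)\times B_\Lambda(0)$ contribute $O(\Lambda^{2-N})$. In $S_i$, such pairs contribute $O(\Lambda^{1-N})+o(1)$ by Lemma \ref{weights}.

{\em Step 2. Reduction to point masses.} On $B_\Lambda(0)$ we have $\chi=1$, and the kernels are at most $C_\Lambda|x-y|^{-N}$. Fix a small $r>0$. The pairs in which one point has $r_j\ge r$ contribute at most $C_{\Lambda,r}t^\eta$. The kernels vanish when both points are within $r$ of the same center. Near two different centers, they differ by at most $C_\Lambda r$ from their values at those centers.

Choose $\Lambda$ and then $r$ in terms of $\delta$, and use (\ref{mass}). Recall that $\mathbf T_i\cdot e=T(\Sigma+o(1))$. Up to errors $O(\delta^2)$, the components of $\mathcal E_i$ are
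\begin{eqnarray*}
&&\sum_{l\ne i}\frac{(1+a_i)(1+a_l)}{|\xi_l-\xi_i|^N}-2\Sigma,\\
&&\sum_{k\le i<l}(1+a_k)(1+a_l)\frac{e\cdot(\xi_l-\xi_k)}{|\xi_l-\xi_k|^{N+2}}-\Sigma,\\
&&\sum_{k\le i<l}(1+a_k)(1+a_l)\frac{R_{i,\nu}(\xi_k)\cdot(\xi_l-\xi_k)}{|\xi_l-\xi_k|^{N+2}},
\end{eqnarray*}
the last one in the direction of a unit vector $\nu\perp e$.

{\em Step 3. Expansion.} For $k<l$,
$$\xi_l-\xi_k=(l-k)\big[(1+\bar b_{kl})e+o(1)\big]+w_l-w_k .$$
Since $w\perp e$, we get $|\xi_l-\xi_k|=(l-k)(1+\bar b_{kl}+O(\delta^2))$. For $k\le i<l$,
$$R_{i,\nu}(\xi_k)\cdot(\xi_l-\xi_k)=-\big[(l-i)w_k+(i-k)w_l\big]\cdot\nu+O(\delta^2)(l-k)+o(1)(l-k)^2 .$$
There are $h$ pairs $k\le i<l$ with $l-k=h$. So the constant terms cancel, and the errors are summable because $N>2$. The linear terms form $\mathcal L(a,b,w)_i$. This proves the lemma.
\medskip

We complete the definition of the map by
$$(\hat a,\hat b,\hat w)=(a,b,w)-\mathcal L^{-1}\mathcal E .$$
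By Lemmas \ref{wiener} and \ref{internal}, this is $O(\delta^2)$. It therefore satisfies (\ref{set}) when $\delta$ is small.

\subsection{Proof of Theorem \ref{t3}}

{\em Step 1. A fixed point.} We have defined a map of $\mathcal P$ into itself. To see that it is continuous, take a convergent sequence in $\mathcal P$.

Each node depends on finitely many unknowns, so nodes and centers converge. The cutoffs $\chi,\Phi_i,\zeta_i$ converge locally uniformly, with bounded Lipschitz constants. By Lemma \ref{geom}(i), the series for $\omega$ converges on bounded sets uniformly over $\mathcal P$. So $\pi_{j,i}$ converges almost everywhere, and $f(x)$ and $f(x)f(y)$ converge weak-$*$ on bounded sets. By (\ref{growth}),
$$\int_{|y|>\Lambda}|y|^{-N}\omega\le C\Lambda^{1-N}.$$
Hence $u$ converges locally uniformly in $\R^n$, and so do $Hf$ and $\nabla Hf$ in $\R^n_+$. The kernels of all the double integrals converge in $L^1_{loc}$. Their tails are uniformly small, by the last inequality and by Step 1 of Lemma \ref{internal}. Thus each $\hat v_i$ and each $\mathcal E_i$ converges, and each $E_{j,i}$ converges weak-$*$. The continuity of $\mathcal J$ and Lemma \ref{wiener} now show that the map is continuous.

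By the Schauder--Tychonoff theorem, it has a fixed point. There (\ref{mult}) holds, and on every chain
\be
S_i=0,\qquad \mathcal C_i(e)=\mathbf T_i\cdot e,\qquad M_i=0,\qquad \hat v_i=v_i .
\label{fixed}
\ee
The right side of (\ref{mult}) is smooth. Bootstrapping in $u=Gf$ shows that $u$ and $f$ are $C^1$ in $\R^n_+$, so (\ref{V}) applies.

{\em Step 2. The multipliers vanish.} Fix $j$, and let $c_*=\sup_{i,l}|c_{j,i}^l|<\infty$. Insert (\ref{mult}) in (\ref{V}), move the derivative from $u$ to $h_lX$, and use (\ref{core}). By the choice of the $h_l$,
\begin{eqnarray}
S_i&=&\mu_{j,i}^{\kappa}\big(c_{j,i}^0+O(\delta^2c_*)\big),\label{c0}\\
\mathcal V(\chi\phi_ie_l)&=&\mu_{j,i}^{\kappa-1}\big(c_{j,i}^l+O(\delta^2c_*)\big),\qquad1\le l\le n,\label{cl}\\
\mathcal V(\chi\phi_iR_{i,\nu})&=&O\big(\delta d\,\mu^{\kappa-1}c_*\big),\qquad|\nu|=1 .\label{cr}
\end{eqnarray}
In the last line we used $|R_{i,\nu}|\le C\delta d$ on $B_{\mu_{j,i}}(\xi_i)$.

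Define vectors $D_i$ by $D_i\cdot X=\mathcal C_i(X)-\mathbf T_i\cdot X$ for constant $X$. By (\ref{fixed}), $D_i\cdot e=0$. Since
$$R_{i+1,\nu}=R_{i,\nu}-d(1+b_i)\big(\nu-(v_i\cdot\nu)e\big),$$
the relations (\ref{balance}), (\ref{slope}) and (\ref{fixed}) give
$$\mathcal V(\chi\phi_{i+1}R_{i+1,\nu})=d(1+b_i)\,D_i\cdot\nu .$$
So (\ref{cr}) yields $|D_i|\le C\delta\mu^{\kappa-1}c_*$. By (\ref{balance}) and the definition of $\mathbf T_i$,
$$\mathcal V(\chi\phi_ie_l)=(D_i-D_{i-1})\cdot e_l .$$
Now (\ref{c0}) and (\ref{cl}) give $c_*\le C\delta c_*$. Hence $c_*=0$.

{\em Step 3. Conclusion.} We have $f=u_+^p$, so $u=Gu_+^p\ge0$. By (\ref{core}),
$$u(\xi_{j,0})\approx\mu_j^{-\beta}\to\infty\quad\mbox{ as }j\to\infty .$$
These points lie in $\{1<x_n<3\}$, by (\ref{A2}) below. In particular $u\not\equiv0$, so $u>0$ in $\R^n_+$.

Since $f$ is locally bounded and (\ref{growth}) holds, $u$ is continuous on $\R^n$, and its integrals over unit balls are uniformly bounded. Thus $u\in L_\alpha$. It satisfies (\ref{IE}), so it is smooth in $\R^n_+$ and solves (\ref{P}). The construction works for every sufficiently small $\epsilon>0$, which proves the theorem.

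\section{Appendix}

{\bf Proof of Lemma \ref{geom}.} By (\ref{set}), every node or center $x$ of the $j$-th chain has the form $P_j+se^j+O(A\theta_j|s|+d_j)$, and satisfies
\be
\frac{\theta_j}{2A}|x-P_j|-\ell_j\le(x-P_j)\cdot e_n\le2A\theta_j|x-P_j|+\ell_j .
\label{A1}
\ee
Note that $\ell_j=o(1)\theta_j$ by (\ref{scales}). Applying (\ref{A1}) to the node $P_j-\ell_je_n$ of the chain $j+1$, we find
$$P_{j+1}-P_j=L_je^{j+1}+o(1),\qquad -CA\theta_j\le(P_{j+1}-P_j)\cdot e_n\le0,$$
with $1/2\le L_j\le2$. Consequently
\be 3/2\le P_{j+1}\cdot e_n\le P_j\cdot e_n\le2 . \label{A2}\ee

Let $x$ and $y$ be centers of the chains $j$ and $k>j$. If $k=j+1$, then (\ref{anchor}) and the orthogonality of $e^j,e^{j+1},e_n$ give
\be |x-y|\ge c\big(\ell_j+|x-P_j|+|y-P_j|\big). \label{A3}\ee

Now let $k\ge j+2$. Then $|P_k-P_j|\le3(k-j)$ and $(P_k-P_j)\cdot e^{k-1}\ge c(k-j)$. The $k$-th chain is almost orthogonal to $e^{k-1}$, so
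\be |y-P_j|\ge c\big(k-j+|y-P_k|\big). \label{A4}\ee
We claim that
\be |x-y|\ge cA^{-1}\theta_j\big(1+|x-P_j|+|y-P_k|\big). \label{A5}\ee
If $|x-y|\ge|y-P_j|/2$, this follows from (\ref{A4}). Otherwise $|x-P_j|\ge c(1+|y-P_k|)$, and (\ref{A1}) and (\ref{A2}) give
$$x_n-y_n\ge\frac{\theta_j}{2A}|x-P_j|-2A\theta_k|y-P_k|-2\ell_j .$$
Since $\theta_k=o(1)\theta_j$, the claim follows again.

Part (i) follows from (\ref{A3})--(\ref{A5}). A point $x\in\Omega_j$ is within $2\rho_j(x)$ of a center of the $j$-th chain. By the definition of $\rho_j$, this distance is negligible compared with the lower bounds (\ref{A3}) and (\ref{A5}), whichever of the two chains has the smaller index. It is also negligible compared with the lower bound for $x_n-1$ given by (\ref{A1}) and (\ref{A2}). This proves (ii).
\medskip

{\bf Proof of Lemma \ref{wiener}.} Since $N>1$, the operator $\mathcal L$ is convolution with a summable sequence of matrices. By Wiener's lemma, it suffices to show that its symbol is invertible at every frequency $s\in\R$. For $h\ge1$, put
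$$X_h=2\cos\frac{hs}2,\qquad Y_h=\frac{\sin(hs/2)}{h\sin(s/2)},$$
with $Y_h$ extended by continuity. Write $\langle X,Y\rangle=\sum_hh^{-N}X_hY_h$. Neither sequence vanishes identically, because $Y_1=1$ and $X_2=X_1^2-2$.

Take $a_k=a\,e^{\mathrm isk}$ and $b_k=b\,e^{\mathrm is(k+1/2)}$. Grouping the terms of the sums by the distance $h$ between their two indices, we get
\begin{eqnarray*}
L^1_k&=&e^{\mathrm isk}\big(\langle X,X\rangle a-N\langle X,Y\rangle b\big),\\
L^2_k&=&e^{\mathrm is(k+1/2)}\big(\langle X,Y\rangle a-(N+1)\langle Y,Y\rangle b\big).
\end{eqnarray*}
By the Cauchy--Schwarz inequality, the determinant is
$$N\langle X,Y\rangle^2-(N+1)\langle X,X\rangle\langle Y,Y\rangle\le-\langle X,X\rangle\langle Y,Y\rangle<0 .$$
Finally,
$$L^3_k=-\sum_{h\ge1}h^{-N-2}\sum_{|r|<h}(h-|r|)\,w_{k+r}.$$
By Fej\'er's formula, its symbol is $-\langle Y,Y\rangle\le-1$. The lemma follows.

\begin{thebibliography}{AMPW}

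\bibitem[AMPW]{AMPW} W. Ao, M. Musso, F. Pacard and J. Wei, Solutions without any symmetry for semilinear elliptic problems, J. Funct. Anal. 270 (2016).

\bibitem[BE]{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991).

\bibitem[CFY]{CFY} W. Chen, Y. Fang and R. Yang, Liouville theorems involving the fractional Laplacian on a half space, Adv. Math. 274 (2015).

\bibitem[CGW]{CGW} W. Chen, Y. Guo and L. Wu, Monotonicity for the fractional semi-linear problem in a half space, arXiv:2603.14627.

\bibitem[CLL]{CLL} W. Chen, C. Li and Y. Li, A direct method of moving planes for the fractional Laplacian, Adv. Math. 308 (2017).

\bibitem[CLZ]{CLZ} Z. Chen, C.-S. Lin and W. Zou, Monotonicity and nonexistence results to cooperative systems in the half space, J. Funct. Anal. 266 (2014).

\bibitem[DFM]{DFM} M. del Pino, P. Felmer and M. Musso, Two-bubble solutions in the super-critical Bahri--Coron's problem, Calc. Var. Partial Differential Equations 16 (2003).

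\bibitem[DFP]{DFP} L. Dupaigne, A. Farina and T. Petitt, Liouville-type theorems for the Lane--Emden equation in the half-space and cones, J. Funct. Anal. 284 (2023).

\bibitem[DPS]{DPS} J. D\'avila, M. del Pino and Y. Sire, Nondegeneracy of the bubble in the critical case for nonlocal equations, Proc. Amer. Math. Soc. 141 (2013).

\bibitem[DSS]{DSS} L. Dupaigne, B. Sirakov and P. Souplet, A Liouville-type theorem for the Lane--Emden equation in a half-space, Int. Math. Res. Not. (2022).

\bibitem[FW]{FW} M. M. Fall and T. Weth, Monotonicity and nonexistence results for some fractional elliptic problems in the half-space, Commun. Contemp. Math. 18 (2016).

\bibitem[GS]{GS} B. Gidas and J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, Comm. Partial Differential Equations 6 (1981).

\bibitem[LS]{LS} Y. Li and P. Souplet, Liouville theorem for monotone solutions of the Lane--Emden system in a half-space, arXiv:2611.02113.

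\bibitem[LWX]{LWX} Y. Y. Li, J. Wei and H. Xu, Multi-bump solutions of $-\Delta u=K(x)u^{\frac{n+2}{n-2}}$ on lattices in $\R^n$, J. Reine Angew. Math. 743 (2018).

\bibitem[M]{M} A. Malchiodi, Some new entire solutions of semilinear elliptic equations on $\R^n$, Adv. Math. 221 (2009).

\bibitem[MW]{MW} L. Mei and J. Wei, A proof of the fractional Lane--Emden conjecture, arXiv:2610.10188.

\bibitem[O]{O} OpenAI, The subcritical H\'enon--Lane--Emden conjecture, preprint (2026), github.com/openai/math.

\bibitem[PWY]{PWY} S. Peng, C. Wang and S. Yan, Construction of solutions via local Pohozaev identities, J. Funct. Anal. 274 (2018).

\bibitem[QX]{QX} A. Quaas and A. Xia, Liouville type theorems for nonlinear elliptic equations and systems involving fractional Laplacian in the half space, Calc. Var. Partial Differential Equations 52 (2015).

\end{thebibliography}

\end{document}
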